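\documentclass[oneside]{amsart}
\usepackage[letterpaper, total={6.5in, 8.5in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Dmu}{\mathscr{D}_{\mu}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Failure of the Strong Hydrodynamical Hopf-Rinow Theorem on the Flat Two-Torus}
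\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 58D05; Secondary 35Q31.}
\keywords{Euler equations, area-preserving diffeomorphisms, minimizing geodesics, Hopf-Rinow theorem, metric betweenness}

\begin{abstract}
Is every attainable configuration of an ideal fluid reached by an Euler flow of least kinetic energy? We show that on the flat two-dimensional torus the answer is negative in every Sobolev class $H^s$, $s>2$. More precisely, for each $k$ we construct an attainable area-preserving diffeomorphism of class $C^k$ such that no third configuration lies metrically between it and the identity. The distance is realized instead by a stationary Euler flow with unbounded vorticity, whose Lagrangian map is not Lipschitz at any intermediate time but is of class $C^k$ at the final time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Following Arnold \cite{Arnold}, motions of an ideal fluid are geodesics of the kinetic energy metric on the group of volume-preserving diffeomorphisms. Ebin and Marsden \cite{EM} made this rigorous in the Sobolev completions $\Dmu^s$, where the metric has a smooth exponential map. It is then natural to ask whether the conclusions of the Hopf-Rinow theorem hold. The weak form of the question asks whether every attainable configuration is reached by a geodesic. The strong form asks whether it is reached by a shortest one.

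In three dimensions Shnirelman \cite{Shn85} answered the strong question in the negative, and Brenier \cite{Brenier} recovered minimizers in a larger class of generalized flows. Shnirelman's argument needs the third dimension, in which trajectories can pass around each other. In two dimensions trajectories are braided, and the problem has remained open; see \cite[Section 5.2]{KMS} and the recent discussion in \cite{SZ}. Shnirelman \cite{Shn04} has announced that minimizing braids are weak solutions of the Euler equations. Several results point toward regularity: the exponential map is Fredholm \cite{EMP}, and sufficiently regular geodesics are as smooth as their endpoints \cite{Heslin}. On the other hand, the same variational problem occurs in reduced magnetohydrodynamics, where Parker \cite{Parker} predicted singular minimizers; see \cite{ZHQB} for numerical evidence.

The closest earlier work is that of Drivas, Heslin and Misio{\l}ek \cite{DHM}. They solve the strong problem on the flat torus near the identity. They then prove that on $\T^2$ the global statement is equivalent to a betweenness condition: every attainable target outside a small closed normal neighborhood has a point of that neighborhood, other than the identity, metrically between itself and the identity. They expect these equivalent statements to be false.

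Our main result, Theorem~\ref{main}, proves that they are false for every $s>2$. We construct a target of arbitrarily high finite regularity for which no configuration at all, apart from the two endpoints, is metrically between. Hence the pathology of Grossman's ellipsoid, discussed in \cite[Section~5]{DHM}, occurs in two-dimensional hydrodynamics.

The mechanism is the following. If a stationary flow is symmetric under $z\mapsto-z$ and all its orbits near the origin have period $2T$, then its time-$T$ map there is $z\mapsto -z$, however singular the flow may be. We construct a flow with a center at which the horizontal velocity behaves like $y^{1/3}$ and at which the period is constant to high order. The center lies in a small core inside a thin shear layer. We do not prescribe the vorticity of the core. Instead we determine it one streamline at a time, from the outside in, by requiring that no pole appear in the complexified equations.

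It remains to show that this flow is minimizing. We use Brenier's idea \cite{Brenier} of comparing trajectories one at a time, but add a Coriolis term to the Lagrangian. In two dimensions this term is a null Lagrangian, a fact related to the description of the Calabi invariant as an average winding number \cite{GG}. Near the center we estimate it by counting crossings of trajectories, in the spirit of Aubry's crossing lemma \cite{Aubry}. We also borrow Liouville's solution formula \cite{Liouville}, used for shear layers by Stuart \cite{Stuart}, the Abel inversion of Bernstein, Greene and Kruskal \cite{BGK}, and hydrostatic coordinates of the kind used in \cite{BrenierHydro}. For flows with constant period and their cut points, see \cite{DMSY}.

Two questions remain open. Our target depends on $k$, and we do not obtain one of class $C^\infty$. We also do not exclude that the target is reached by a geodesic which is not minimizing, so the weak problem is not settled.

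Section~\ref{background} collects notation and classical tools. Section~\ref{HR} states the main theorem and deduces it from the existence of the singular flow. In Section~\ref{wall} we construct a smooth flow along a wall, and in Section~\ref{layer} we replace the wall by a shear layer containing the core. Section~\ref{minimality} proves that the trajectories are minimizing.

\section{Technical background}\label{background}

We write $\T^2$ for a flat square torus. Its side is immaterial, since length and time can be rescaled. Points are denoted by $z=(x,y)=x+iy$. The positive constants $C$ and $c$ may change from line to line.

For $s>2$ let $\Dmu^s$ be the group of area-preserving $H^s$ diffeomorphisms of $\T^2$, with identity $e$. As in \cite{DHM}, a curve in $\Dmu^s$ is admissible if it is piecewise $C^1$ and regular. Its length and action are
\[
\mathcal L(\sigma)=\int\|\dot\sigma\|_{L^2}\,dt,\qquad \mathcal A(\sigma)=\frac12\int\|\dot\sigma\|_{L^2}^2\,dt .
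\]
The infimum of lengths defines a nondegenerate distance \cite[Lemma 2.2]{DHM}. We call $\eta$ attainable if $\dist(e,\eta)<\infty$. We say that $\xi$ is metrically between $e$ and $\eta$ if $\dist(e,\xi)+\dist(\xi,\eta)=\dist(e,\eta)$. Curves starting at $e$ are identified with their lifts to $\R^2$.

A stream function $\psi$ has velocity $\bu=(u,w)=(\psi_y,-\psi_x)$ and vorticity $\omega=\Delta\psi$. If $\omega$ is locally a function of $\psi$, then $\bu$ is a stationary Euler flow with pressure $p=h-\frac12|\bu|^2$, where the Bernoulli function $h$ satisfies $dh=\omega\,d\psi$. Trajectories obey $\ddot z=-\nabla p$. It follows that, for every $\lambda\in\R$, they are critical points with fixed endpoints of
\begin{equation}\label{S}
\cS(z)=\int_0^T\Bigl(\tfrac12|\dot z|^2-p(z)+\lambda\bigl(\psi(z)-y\dot x\bigr)\Bigr)dt .
\end{equation}
The next lemma is the reason we may take $\lambda\ne0$.

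\begin{lemma}\label{null}
Among piecewise $C^1$ curves $\sigma=(\sigma_1,\sigma_2)$ in $\Dmu^s$ which start at $e$ and whose velocity has zero spatial mean, the quantity
\[
I(\sigma)=\int_{\T^2}\int\bigl(\sigma_2(t,a)-a_2\bigr)\,\dot\sigma_1(t,a)\,dt\,da
\]
depends only on the endpoint.
\end{lemma}

\begin{proof}
The lifts of two such curves have zero mean displacement, so they have the same endpoint. The inclusion of the translations into the identity component of $\Dmu^s$ is a homotopy equivalence \cite{EE,EM}. Hence the curves are homotopic with fixed endpoints. Subtracting the mean displacement, we may assume that it vanishes throughout the homotopy $\sigma^\vartheta$. Then
\[
\partial_\vartheta I=\iint\bigl(\partial_\vartheta\sigma_2\,\dot\sigma_1-\dot\sigma_2\,\partial_\vartheta\sigma_1\bigr)\,da\,dt .
\]
At each time the inner integral is that of the cross product of two divergence-free fields of zero mean. This cross product is the Jacobian of their stream functions, so its integral vanishes.
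\end{proof}

We will use three classical tools. The first is the Abel transform
\[
\cR f(p)=\int_0^\infty f(p+t^2/2)\,dt .
\]
It is a bijection of the smooth functions vanishing on a given half-line $[p_*,\infty)$, with inverse $-\frac2\pi\partial_p\cR$. Put $\langle\Pi\rangle(h)=\frac1{2\pi}\int_0^{2\pi}\Pi(\sqrt{2h}\cos t)\,dt$. For $g\in C^3_c([0,\infty))$, the inversion formula for the Radon transform of a radial function reads
\begin{equation}\label{radon}
\bigl\langle|\partial_x|\rho\bigr\rangle=g\qquad\text{if}\quad\rho(x)=\cR g(x^2/2).
\end{equation}

The second is Liouville's formula \cite{Liouville}. If $\Theta$ is holomorphic and $\Theta'\ne0$, then
\begin{equation}\label{liou}
\psi=\eps\log\frac{2\cosh(\Im\Theta/\eps)}{|\Theta'|}\qquad\text{solves}\qquad\Delta\psi=\frac4\eps e^{-2\psi/\eps}.
\end{equation}
Writing $\mathsf t=\tanh(\Im\Theta/\eps)$ and $J=\Im(\overline{\Theta'}\Theta''/\Theta')$, one computes
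\begin{equation}\label{lioup}
u-iw=\mathsf t\,\Theta'-i\eps\frac{\Theta''}{\Theta'},\qquad
\omega=\frac{1-\mathsf t^2}{\eps}|\Theta'|^2,\qquad
p=-\frac12|\Theta'|^2-\eps\,\mathsf tJ-\frac{\eps^2}2\Bigl|\frac{\Theta''}{\Theta'}\Bigr|^2 .
\end{equation}
Conversely, on a simply connected domain every solution satisfies $e^{-\psi/\eps}=\eps|G'|/(1+|G|^2)$ for a meromorphic function $G$, unique up to a rotation of the Riemann sphere. Formula \eqref{liou} is the case $G=e^{i\Theta/\eps}$.

The third is the abstract Cauchy-Kovalevskaya theorem \cite{Nishida}. Let $X_\varrho$, $0\le\varrho\le1$, be a decreasing scale of Banach spaces. Suppose that $\mathcal F(t,V)$ is holomorphic and maps the unit ball of $X_\varrho$ to $X_{\varrho'}$ with Lipschitz constant $C/(\varrho-\varrho')$ whenever $\varrho'<\varrho$. If $V(0)$ and $\mathcal F(t,0)$ have sufficiently small norm $m$ in $X_1$, then $V'=\mathcal F(t,V)$ has a unique holomorphic solution for $|t|<t_0$, of norm $O(m)$ in $X_0$. Here $t_0$ depends only on $C$.

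\section{Metric betweenness and the Hopf-Rinow problem}\label{HR}

In this section we state the main result and reduce it to the construction of one stationary flow.

\begin{theorem}[No intermediate configurations]\label{main}
For every integer $k\ge3$ there is an area-preserving $C^k$ diffeomorphism $\eta\ne e$ of $\T^2$ with the following property. For every $2<s\le k$, the map $\eta$ is attainable in $\Dmu^s$, and the only elements of $\Dmu^s$ metrically between $e$ and $\eta$ are $e$ and $\eta$. In particular, no admissible curve from $e$ to $\eta$ minimizes length.
\end{theorem}

By \cite[Theorem 3.1]{DHM}, such an $\eta$ lies outside every sufficiently small closed normal neighborhood of $e$. This gives the following.

\begin{corollary}
For every $s>2$ the strong hydrodynamical Hopf-Rinow theorem fails in $\Dmu^s(\T^2)$, and both equivalent conditions of \cite[Theorem 5.1]{DHM} are false.
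\end{corollary}

The flow we need is described in the next proposition, whose proof occupies Sections~\ref{wall}--\ref{minimality}. We denote its Lagrangian map by $\gamma_t=(X_t,\,\cdot\,)$.

\begin{proposition}[A singular minimizer]\label{flow}
For every integer $N\ge5$ there exist a nonempty finite set $\Sigma\subset\T^2$, a stationary Euler flow with $\psi\in C^1(\T^2)\cap C^N(\T^2\setminus\Sigma)$ and $p\in C^1(\T^2)$, and numbers $T,\lambda>0$ with $\lambda T<\frac12$, having the following properties.
\begin{enumerate}
\item[(i)] Near each point of $\Sigma$, taken as the origin, $\psi$ is even in $x$ and in $y$. The map $(x,y)\mapsto(x,u)$ is a homeomorphism whose inverse $y=Y(x,u)$ is analytic, with $Y_u\asymp x^2+u^2$. In the coordinates $(x,u)$ the flow and $h$ are analytic, $h$ has a nondegenerate minimum $h_0$ at the origin, and $\psi$ is an analytic function of $h$.
\item[(ii)] Near this point the orbit at level $h$ has half-period $T+\delta(h)$, where $\delta$ is analytic and $\delta=O((h-h_0)^N)$. Moreover $\partial_uX_t(0)>0$ for $0<t<T$.
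\item[(iii)] For every $a\notin\Sigma$, the trajectory $t\mapsto\gamma_t(a)$ is the unique minimizer of \eqref{S} among $H^1$ curves in $\R^2$ with the same endpoints.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Take $N=2k+4$ and $\eta=\gamma_T$. We first show that $\eta$ is regular and that $\gamma$ can be approximated by admissible curves. The modifications below are made near each point of $\Sigma$.

For large $j$ let $D_j$ be the disc $\{h\le h_0+1/j\}$. Let $\chi_j(h)$ be a cutoff equal to $1$ on $D_j$ and supported in $D_{j/2}$. Write $\psi=\psi_1+\psi_2$, where $\psi_2$ is the function of $h$ supported in $D_{j/2}$ with $d\psi_2=-\chi_j(\delta/T)\,d\psi$. The flows of $\psi_1$ and $\psi_2$ commute. The orbits of $\psi_1$ in $D_j$ have half-period exactly $T$, so by symmetry its time-$T$ map there is $z\mapsto-z$. Up to a constant, $\psi_2$ vanishes at the origin to order at least $2N$ in $(x,u)$. By (i), each derivative in $(x,y)$ lowers this order by at most three. Hence $\psi_2\in C^{k+2}$.

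We now smooth $\psi_1$ without changing its time-$T$ map. Put $\tilde Y=Y+cj^{-1}u\,\chi(j(x^2+u^2))$, where $\chi$ is a cutoff with small support, equal to $1$ near $0$. If $c$ is small then $\tilde Y_u\asymp1/j$ on $D_j$. Transporting $h$ by $(x,u)\mapsto(x,\tilde Y)$ gives a smooth even function $\tilde h$ on $D_j$ with a nondegenerate minimum. At a point of $D_j$, let $\tilde\psi_1$ be $1/(2T)$ times the area enclosed by the level curve of $\tilde h$ through that point. This function is smooth, its gradient is bounded uniformly in $j$, and all its orbits have period $2T$. After adding a constant it agrees with $\psi_1$ near $\partial D_j$. Extended by $\psi_1$, it is therefore a $C^{k+2}$ function with the same time-$T$ map as $\psi_1$.

Let $\gamma^j$ be the flow of $\tilde\psi_1$ followed by that of $\psi_2$, each run for time $T$. This is an admissible curve from $e$ to $\eta$ in $\Dmu^s$, and in particular $\eta\in C^k$. Outside $D_{j/2}$ its trajectories are those of $\gamma$, and inside they have bounded length. Hence
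\[
\mathcal L(\gamma^j)\to T\|\bu\|_{L^2},\qquad I(\gamma^j)\to I(\gamma).
\]
By Lemma~\ref{null}, $I(\sigma)=I(\gamma)$ for every curve $\sigma$ from $e$ to $\eta$ with velocity of zero mean.

Now let $\sigma:[0,T]\to\Dmu^s$ be any admissible curve from $e$ to $\eta$, and let $m(t)$ be the mean of its velocity. Much as in \cite[Lemma 3.5]{DHM}, we remove the mean by setting $\tilde\sigma=\sigma-\int_0^tm$. The lift of $\sigma(T)$ differs from $\gamma_T$ by a period of the torus, and this period equals $\int_0^Tm$. So $\tilde\sigma(T)=\gamma_T$. The integrals of $p$ and $\psi$ are unchanged by area-preserving maps, and $I(\tilde\sigma)=I(\gamma)$. Consequently
\begin{equation}\label{excess}
\mathcal A(\sigma)-\mathcal A(\gamma)=\frac{|\T^2|}2\int_0^T|m|^2\,dt+\int_{\T^2}\Bigl(\cS\bigl(\tilde\sigma(\cdot,a)\bigr)-\cS\bigl(\gamma(\cdot,a)\bigr)\Bigr)da .
\end{equation}
The last integrand is nonnegative by (iii). It follows that $\dist(e,\eta)=T\|\bu\|_{L^2}$.

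Suppose finally that $\xi\ne e,\eta$ is metrically between $e$ and $\eta$. Put $t_0=T\,\dist(e,\xi)/\dist(e,\eta)\in(0,T)$. Concatenating almost minimizing curves of constant speed gives admissible curves $\sigma^j$ with $\sigma^j(t_0)=\xi$ and $\mathcal A(\sigma^j)\to\mathcal A(\gamma)$. By \eqref{excess}, their mean velocities tend to zero in $L^2$. Moreover, along a subsequence, $\tilde\sigma^j(\cdot,a)$ is a minimizing sequence for $\cS$ for almost every $a$.

Since $\lambda T<\frac12$, the functional $\cS$ is coercive on $H^1$ curves with given endpoints. It is also weakly lower semicontinuous. By (iii), these trajectories therefore converge uniformly to $\gamma(\cdot,a)$, and so $\xi=\gamma_{t_0}$. But on the line $x=0$ we have $|X_{t_0}|\asymp|u|\asymp|y|^{1/3}$ near the origin, by (i) and (ii). Thus $\gamma_{t_0}$ is not Lipschitz, a contradiction.
\end{proof}

\section{A stationary flow along a wall}\label{wall}

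In this section we construct the smooth flow which will surround the shear layer. The essential point is that its pressure Hessian is largest at a single point of the wall.

\begin{proposition}[The wall flow]\label{outer}
There exist $L,d>0$ with $L/2d\in\Z$, a smooth function $F_0$ vanishing near $0$, and a smooth solution of $\Delta\psi_0=F_0(\psi_0)$ on $(\R/L\Z)\times[0,d]$, even in $x$, such that
\[
\psi_0=0\ \text{ and }\ \partial_y\psi_0>0\ \text{ on }y=0,\qquad \psi_0>0\ \text{ for }y>0,\qquad\partial_y\psi_0=0\ \text{ on }y=d,
\]
and the following hold.
\begin{enumerate}
\item[(a)] The operator $\Delta-F_0'(\psi_0)$, with Dirichlet condition on $y=0$ and Neumann condition on $y=d$, is invertible on functions even in $x$.
\item[(b)] The pressure satisfies $\nabla^2p_0\le(\Omega^2-c|z|^2)\Id$ for $|x|\le L/2$, where $\Omega^2=\partial_x^2p_0(0)>0$.
\end{enumerate}
\end{proposition}

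The flow will be long and thin, so we begin with the hydrostatic limit. Given $F$ with primitive $\cH$, let $\Psi(y,p)$ be defined by
\[
\Psi_{yy}=F(\Psi),\qquad\Psi(0,p)=0,\qquad\Psi_y(0,p)=\sqrt{2(\cH(0)-p)} .
\]
Fix a small $\ell>0$. We call $\cH$ \emph{balanced} if $\Psi_y$ first vanishes at $y=\pi/2$ for every $p\in[0,\ell]$. We consider smooth, even, $L$-periodic functions $P$ with values in $[0,\ell]$ such that
\[
P(0)=0,\qquad P''(0)=1,\qquad P'>0\ \text{ on }(0,L/2),\qquad P''(L/2)<0 .
\]
For $\psi=\Psi(y,P(x))$ we define the first correction $q$ to the pressure by
\begin{equation}\label{q}
q_y=\psi_y\psi_{xx}-\psi_x\psi_{xy},\qquad q(x,0)=0 .
\end{equation}
We write $\bar y=\pi/2-y$.

\begin{lemma}\label{hydro}
There exist $\ell$, $L$, $P$ and a balanced $\cH$, constant near $0$, such that for $|x|\le L/2$ and $0\le y\le\pi/2$,
\begin{equation}\label{three}
P''\le1-cx^2,\qquad q_{xx}(0,y)\le-cy^2,\qquad q_{yy}\le1-c(x^2+\bar y^2).
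\end{equation}
\end{lemma}

\begin{proof}
The function $\cH=(1-\psi^2)/2$ is balanced, with $\Psi=\sqrt{1-2p}\,\sin y$ and
\begin{equation}\label{qlin}
q=-\frac12\sin^2y\,\Bigl(P''+\frac{2P'^2}{1-2P}\Bigr).
\end{equation}
Here the second inequality in \eqref{three} requires $P''''(0)>-4$ and the third requires $P''''(0)<-4$. We remove this conflict by changing $\cH$ near the top of the channel.

On the levels $h=\cH(\psi)\le\frac14$ we describe $\cH$ by the function $f(h)=-d\psi/dh$, initially equal to $(1-2h)^{-1/2}$. The point at which $\Psi_y=v$ lies at distance
\[
S(p,v)=\int_0^vf(p+t^2/2)\,dt
\]
below the first zero of $\Psi_y$. Hence adding to $f$ a function $\tilde f$ which vanishes for $h\ge2\ell$ moves that zero by $\cR\tilde f(p)$.

Particles obey $\dot x=v$ and $\dot v=-P'$, and \eqref{q} says that $q_y=-\ddot y$. For balanced $\cH$ this gives $q_y=(v\partial_x-P'\partial_v)^2S$. With $f$ and $f'$ evaluated at $P+v^2/2$, we find
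\begin{equation}\label{qy}
q_y=P''v(vS_p-f)+P'^2(v^2S_{pp}-vf'-S_p).
\end{equation}
Since $\partial_y=-f^{-1}\partial_v$, it follows that
\[
q_{yy}=A_1P''+A_2P'^2,\qquad A_1=1-\frac{2vS_p}f,\qquad A_2=\frac{2(f'-vS_{pp})}f .
\]

Let $\varphi$ be the inverse Abel transform of a nonnegative bump function supported in $(1,2)$. Then $\cR\varphi=0$ on $[0,1]$ and $\varphi'(0)<0$. We normalize so that $\varphi'(0)=-1$ and take
\[
f=(1-2h)^{-1/2}+\delta\ell\,\varphi(h/\ell),
\]
with $\delta>0$ so small that $f'\ge\frac12$. The new $\cH$ is balanced. The change in $S$ is $\delta\ell^{3/2}$ times a fixed smooth function of $(p/\ell,v/\sqrt\ell)$, and it vanishes where $h\ge2\ell$. By \eqref{qy}, $q_{xxy}(0,y)$ therefore changes by $O(\delta\ell^{1/2})$, and only where $\bar y\le C\ell^{1/2}$.

Choose $P$ so that $-\frac12\le P''\le1-(2-\delta)x^2$ for $|x|\le L/2$, with equality on the right near $x=0$. This is possible for every small $L$. By \eqref{qlin},
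\[
q_{xx}(0,y)=-\delta\sin^2y+O(\delta\ell)\,\mathbf 1_{\{\bar y\le C\ell^{1/2}\}} .
\]
Thus the first two inequalities in \eqref{three} hold for small $\ell$.

For the third, note that $A_1=-\cos2y$ where $h\ge2\ell$, while $S_p\ge v/2$ where $h\le2\ell$. Hence $-1\le A_1\le1-c\bar y^2$. The function $A_2$ is even in $\bar y$ and equals $2-2\delta+O(\delta\ell)$ at $\bar y=p=0$. Fix $\ell$ small, and then take $L$ small. Where $|P''|\le\frac12$ we have $q_{yy}\le\frac12+CL^2$. Where $P''\ge\frac12$, using $|P'|\le|x|$, we have
\[
q_{yy}\le1-(2-\delta)x^2-\tfrac c2\bar y^2+\bigl(2-\tfrac32\delta+C\bar y^2+Cx^2\bigr)x^2\le1-\tfrac\delta4x^2-\tfrac c4\bar y^2 .
\]

Finally, multiply $F$ by a cutoff in $\psi/\delta'$ which vanishes for $\psi\le\delta'$ and equals $1$ for $\psi\ge2\delta'$, keeping $\cH$ unchanged in the latter range. The first zero of $\Psi_y$ moves by a function of $p$ which is $O(\delta'^3)$ in $C^\infty$. We restore the balance by Abel inversion. As $\delta'\to0$, every $p$-derivative of $\Psi$ converges in $C^2$ with respect to $y$, because $F(\psi)$ and the $p$-derivatives of $\Psi$ are $O(\delta')$ in the cutoff region. Near $y=\pi/2$ the convergence is smooth. Hence $q_{yy}$ and $q_{xxyy}$ converge uniformly. For every balanced profile, $q=q_y=0$ on $y=0$, and $q_{yy}$ is even in $x$ and in $\bar y$ with value $1$ at $x=\bar y=0$. So \eqref{three} persists for small $\delta'$.
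\end{proof}

\begin{proof}[Proof of Proposition \ref{outer}]
Let $\phi=\Psi_p$ and $V=F'(\Psi)$. Then $\phi_{yy}=V\phi$, $\phi(0)=0$ and $\phi_y(\pi/2)=0$. The identity $\Psi_y\phi_y-\Psi_{yy}\phi=-1$ shows that $\phi<0$ for $y>0$. Hence $\phi$ is the ground state of $-\partial_y^2+V$ with these boundary conditions, and its eigenvalue is zero. Put $m(p)=\int\phi^2\,dy$.

We may assume that the Hadamard finite part
\begin{equation}\label{fp}
\mathrm{f.p.}\int_0^{L/2}\frac{dx}{m(P)P'^2}
\end{equation}
is nonzero. Indeed, its second variation is positive along rapidly oscillating perturbations of $P$ compactly supported in $(0,L/2)$, and sufficiently small such perturbations preserve \eqref{three}.

We now solve, for small $\kappa$,
\begin{equation}\label{thin}
\kappa^2\psi_{xx}+\psi_{yy}=F_\kappa(\psi),\qquad\psi(x,0)=0,\qquad\psi_y(x,\pi/2)=0 .
\end{equation}
Seek formal expansions $\psi=\Psi(y,P)+\sum\kappa^{2j}\psi_j$ and $F_\kappa=F+\sum\kappa^{2j}F_j$. At order $j$ we must solve
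\[
(\partial_y^2-V)\psi_j=F_j(\Psi)+\text{known terms},
\]
which is possible if the right side is orthogonal to $\phi$ for each $x$. Let $F_j$ be the first variation of $F$ produced by a change $\tilde f$ of $f$ on the levels $h\le2\ell$. Integrating the linearized equation for $\Psi$ against $\phi$, and using $F(\Psi)\phi=1$ at $y=\pi/2$, gives
\[
\int F_j(\Psi)\phi\,dy=-\cR\tilde f(P).
\]
Every smooth even $L$-periodic function is a smooth function of $P$. So Abel inversion supplies $F_j$, and $F_j$ vanishes near $0$. Truncating both series at order $M$ defines $F_\kappa$ and an approximate solution $\psi^M$ with error $O(\kappa^{2M+2})$ in $C^\infty$.

The linearization at $\psi^M$ has the form $\Lambda_\kappa=\kappa^2\partial_x^2+\partial_y^2-V-\kappa^2V_1+O(\kappa^4)$. We claim that on even functions
\begin{equation}\label{apriori}
\|\zeta\|_{L^2}\le C\kappa^{-2}\|\Lambda_\kappa\zeta\|_{L^2}.
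\end{equation}
If not, there is a sequence with $\kappa\to0$, $\|\zeta\|_{L^2}=1$ and $\kappa^{-2}\Lambda_\kappa\zeta\to0$. Testing with $\zeta$ bounds
\[
\iint\zeta_x^2+\kappa^{-2}\iint(\zeta_y^2+V\zeta^2).
\]
Hence a subsequence converges, weakly in $H^1$ and strongly in $L^2$, to $\alpha(x)\phi$ with $\alpha\ne0$ even and periodic. Testing with functions $\tilde\alpha(x)\phi$ gives an equation of the form $(m(P)\alpha')'=V_2(x)\alpha$. The same argument applied to $\partial_x\psi^M$ shows that $P'$ solves this equation. Its general solution on $(0,L/2)$ is therefore $P'\bigl(c_1+c_2\int dx/(mP'^2)\bigr)$. A nonzero solution which is even about both $0$ and $L/2$ exists only if \eqref{fp} vanishes. This proves \eqref{apriori}.

It follows that $\Lambda_\kappa^{-1}:L^2\to H^2$ has norm $O(\kappa^{-4})$. For large $M$, the contraction principle gives a solution $\psi_\kappa$ of \eqref{thin} at distance $O(\kappa^{2M-2})$ from $\psi^M$ in $H^2$, and its linearization is still invertible. Elliptic regularity loses only a fixed power of $\kappa$ per derivative. So $\psi_\kappa\to\Psi(y,P)$ in $C^8$ if $M$ is large. Set $\psi_0(x,y)=\kappa\psi_\kappa(x,y/\kappa)$ and $d=\kappa\pi/2$, choosing $\kappa$ so that $L/2d\in\Z$. Everything except (b) is now proved.

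The vertical Euler equation gives $p_0(x,\kappa y)=P_\kappa(x)+\kappa^2q_\kappa(x,y)$, where $q_\kappa$ is defined from $\psi_\kappa$ by \eqref{q}. Here $P_\kappa\to P$ up to a constant, and $q_\kappa\to q$, in $C^6$. At the stagnation point $(0,d)$ we have $\partial_y^2p_0=\partial_x^2p_0$. Also $\partial_x\partial_yq_\kappa$ vanishes on $x=0$ and on $\bar y=0$. Using evenness and \eqref{three}, we obtain at the point $(x,\kappa y)$
\[
\Omega^2-\partial_x^2p_0\ge c(x^2+\kappa^2y^2),\qquad
\Omega^2-\partial_y^2p_0\ge c(x^2+\bar y^2+\kappa^2),\qquad
|\partial_x\partial_yp_0|\le C\kappa|x|\bar y .
\]
For small $\kappa$ the square of the last quantity is at most a quarter of the product of the first two. Fixing such a $\kappa$ proves (b).
\end{proof}

\section{A shear layer with a singular core}\label{layer}

The even reflection of $\psi_0$ has a vortex sheet on $y=0$. In this section we replace the sheet by a layer of thickness $\eps$ which contains the singular core.

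Choose $b'>0$ so that, for $0\le y\le b'$, we have $\partial_y\psi_0>0$ and $F_0$ vanishes near the values of $\psi_0$. There $\psi_0=\Im\Theta_0$, with $\Theta_0$ holomorphic, odd and real on the real axis. Next choose $b<b'/2$ so small that $\max_{y\le b}\psi_0<\min_{y=b'}\psi_0$, and that Proposition~\ref{outer}(a) still holds when the Dirichlet condition is moved to $y=b/2$.

\subsection{The exterior of the core}

Let $\Theta_e$ be holomorphic in $|y|<b$, continuous up to the boundary, odd, real on the real axis, and close to $\Theta_0$, with $L$-periodic derivative. In estimates we rescale length and time so that on the real axis
\[
\tfrac12\bigl(1-\Theta_e'(x)^2\bigr)=\tfrac12x^2-c_0x^4+O(x^6).
\]
By Proposition~\ref{outer}(b), $c_0>0$. The rescaling multiplies $\eps$ by a factor bounded above and below, and preserves \eqref{liou} up to an additive constant.

Define a polynomial $g$ and a number $A>0$ by
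\[
g''(h)=-A\bigl(1-(2h)^{N-1}\bigr)^N,\qquad g(\tfrac12)=g'(\tfrac12)=0,\qquad g(0)=-1 .
\]
Thus $g'>0$ on $[0,\frac12)$. For small $\ba=(a_0,a_2,\dots,a_N)\in\R^N$ put
\[
g_\ba(h)=g(h)+(1-2h)^{N+2}(a_0+a_2h^2+\dots+a_Nh^N).
\]
On the real axis we extend $g_\ba$ by zero for $h\ge\frac12$. Let
\[
\rho(x)=\cR g_\ba(x^2/2),\qquad\theta(\zeta)=\frac1\pi\int_{-1}^1\frac{\rho(t)}{\zeta-t}\,dt,\qquad\Pi(x)=-\Re\theta'(x+i0)-\frac A3x^4 .
\]
On $[-1,1]$ the function $\rho$ is $(1-x^2)^{N+5/2}$ times an even polynomial. Hence $\theta$ is a polynomial plus a polynomial multiple of $(\zeta^2-1)^{N+5/2}$, and $\Pi$ is a polynomial on $[-1,1]$. In particular, $\theta$ and its first $N+2$ derivatives become entire after the substitution $\zeta=\cosh\varpi$.

We have $\Im\theta(x+i0)=-\rho$ and $\Re\theta'(x+i0)=|\partial_x|\rho$. So \eqref{radon} gives
\begin{equation}\label{tau}
\tau_\ba(h):=-\frac{d}{dh}\langle\Pi\rangle=g_\ba'(h)+Ah .
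\end{equation}
For $\ba=0$ the derivative $\tau_\ba'$ is positive for $h>0$ and vanishes to order exactly $N-1$ at $h=0$.

Define $r$ and $\nu$ by $c_0r^4=A\eps/3$ and $\nu=\eps/r^2$, so that
\[
\eps\asymp r^4,\qquad\nu\asymp r^2 .
\]
Consider the periodic harmonic function on $0<y<b$ which equals $-r\rho(x/r)$ on $y=0$, $|x|\le L/2$, and vanishes on $y=b$. It is the imaginary part of an odd holomorphic function $\theta_r$, which extends by reflection across the axis away from $[-r,r]+L\Z$. For $|x|\le L/2$, the difference $\theta_r(z)-r\theta(z/r)$ is holomorphic and is $O(r^2)$ with all derivatives. We set
\[
\Theta=\Theta_e+\eps\theta_r
\]
and let $\psi^{\rm in}$ be given by \eqref{liou}. All estimates in this subsection and the next are uniform in $\Theta_e$ and $\ba$, and all objects depend continuously on $(\Theta_e,\ba,\eps)$.

Near the origin we use \emph{core variables}
\[
(x,y)=(r\hat x,\eps r\hat y),\qquad(u,w)=(r\hat u,\eps r\hat w),\qquad(\psi,p,h)=(\eps r^2\hat\psi,r^2\hat p,r^2\hat h)+\text{constants}.
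\]
Time is not rescaled. We omit the hats until the end of the next subsection. Substituting in \eqref{liou} and \eqref{lioup} gives, as $\eps\to0$,
\begin{equation}\label{expand}
\psi^{\rm in}\to\tfrac12(y-\rho(x))^2+\tfrac12x^2,\qquad p=\tfrac12x^2+\nu\Pi(x)+O(\nu^2),
\end{equation}
in $C^4$ on bounded subsets of $\{y\ge0\}$.

\begin{lemma}\label{edge}
For small $\eps$, the function $\psi^{\rm in}$ has a closed streamline $\Gamma$ surrounding the slit $[-1,1]$. Along $\Gamma$, the quantities $K_1=u^2/2$ and $w_1=w$ are functions of $x$, even and odd respectively, which extend holomorphically to $|x|<6$. There
\[
K_1=\tfrac12(1-x^2)-\nu\Pi+c_1+O(\nu^2),\qquad w_1\to\sqrt{1-x^2}\,\rho'-x,
\]
where $c_1=O(\nu)$ is a constant and $\Pi$ denotes the polynomial continuation.
\end{lemma}

\begin{proof}
Introduce elliptic coordinates by $x+i\eps y=\cosh(\eps\Xi+i\vartheta)$, and put $t=\cos\vartheta$. The functions $\psi^{\rm in}$, $p$, $u^2$ and $w$ are even in $\vartheta$. Since $\theta$, $\theta'$ and $\theta''$ are entire in $\eps\Xi+i\vartheta$, they extend holomorphically to any bounded set of complex $(\Xi,t)$ once $\eps$ is small. The expansions \eqref{expand} remain valid there. In particular
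\[
\psi^{\rm in}\to\tfrac12(1-t^2)\bigl(\Xi-\tilde\rho(t)\bigr)^2+\tfrac12t^2,
\]
where $\tilde\rho=\rho/\sqrt{1-t^2}$ is an even polynomial.

We solve $\psi^{\rm in}(\Xi(t),t)=C$ for a constant $C$ and a bounded even holomorphic function $\Xi$ on $|t|<7$. The limiting equation has the solution $\Xi=1+\tilde\rho$, $C=\frac12$. Its linearization $(\dot\Xi,\dot C)\mapsto(1-t^2)\dot\Xi-\dot C$ is an isomorphism, so the implicit function theorem applies. On $[-1,1]$ the function $1+\tilde\rho$ is an average of $1+g_\ba$ over a chord of the unit disc, and is therefore positive. Hence the curve surrounds the slit.

Along the curve, $x=t\cosh(\eps\Xi)=t+O(\eps^2)$. The expansion of $K_1$ follows from \eqref{expand}, because $p+\frac12(u^2+\eps^2w^2)$ is constant on $\Gamma$. The limit of $w_1$ follows from \eqref{lioup}.
\end{proof}

\subsection{Filling the core}

Normalize $h$ so that $h=\frac12$ on $\Gamma$. Where $u>0$ we use $(x,h)$ as coordinates, with unknowns $K=u^2/2$ and $w$. Let $f(h)=d\psi/dh$, the reciprocal of the vorticity $u_y-\eps^2w_x$. The vorticity relation and incompressibility become
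\begin{equation}\label{system}
K_h+\eps^2ww_h=1+\eps^2fw_x,\qquad2Kw_h-wK_h=-fK_x .
\end{equation}
With $Q=2K+\eps^2w^2$, these equations give
\begin{equation}\label{pole}
Q\,w_h=w-f\,(K_x-\eps^2ww_x).
\end{equation}
We regard $f$ as an unknown, determined by the requirement that $w_h$ have no pole at the zeros of $Q$.

\begin{lemma}\label{fill}
For small $\eps$, the system \eqref{system} has a holomorphic solution $(K,w,f)$ on $|x|<4$, $|h-\frac12|<1$, with $(K,w)=(K_1,w_1)$ at $h=\frac12$. It is real for real arguments, $K$ is even and $w$ is odd in $x$, and
\[
K=K_1+h-\tfrac12+O(\eps^2),\qquad f\to1+g_\ba\quad\text{as }\eps\to0,
\]
where $g_\ba$ denotes the polynomial. At $h=\frac12$, the function $f$ and its first $N-1$ derivatives agree with those of the exterior flow $\psi^{\rm in}$.
\end{lemma}

\begin{proof}
For $\eps=0$ there is a polynomial solution
\[
K^0=h-\tfrac12x^2,\qquad f^0=1+g_\ba,\qquad w^0=uY^0_x-xf^0,
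\]
where $Y^0(x,u)=\int_0^uf^0\bigl(\frac{x^2+t^2}2\bigr)dt$ and $u^2=2K^0$. Its data at $h=\frac12$ are the limits in Lemma~\ref{edge}.

Write $K=K_1+h-\frac12+\eps\tilde K$, and take $V=(\tilde K,w-w^0)$ as the unknown, on a disc $|x|<R$ with $4\le R\le5$. For bounded $V$ and small $\eps$, the function $Q$ is close to $2h-x^2$. As a function of $x^2$ it has exactly one zero, which is simple and lies in $|x|<2$, and $|Q|\ge1$ on $|x|=R$. Define $f$ to be the value at this zero of
\[
\frac{w/x}{(K_x-\eps^2ww_x)/x}.
\]
The denominator is close to $-1$. With this choice, \eqref{pole} defines $w_h$ as a holomorphic function, which we estimate by the maximum principle. The first equation of \eqref{system} becomes $\tilde K_h=\eps(fw_x-ww_h)$.

We have obtained an equation $V_h=\mathcal F(h,V)$ in which $\mathcal F(h,0)=o(1)$ and every $x$-derivative of $V$ carries a factor $\eps$. On the scale of discs of radius $R=R_0+\eps\varrho$, $0\le\varrho\le1$, the abstract Cauchy-Kovalevskaya theorem therefore applies with constants independent of $\eps$. A bounded number of steps along each ray, each costing $\eps$ in the radius, covers $|h-\frac12|<1$ and gives $V=o(1)$. The equation for $\tilde K$ then gives $\tilde K=O(\eps)$.

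For the last assertion, note that the exterior flow also satisfies \eqref{system}, with its own $f$. Its $h$-derivatives of order at most $N$ on $\Gamma$ are polynomials in $1/u$, $1/\omega$ and the derivatives of $\psi^{\rm in}$ of order at most $N+1$. The latter are holomorphic along the complexified curve $\Gamma$. At a zero of $Q$ we have $u^2=-\eps^2w^2\ne0$. So these $h$-derivatives have no pole there.

Now differentiate \eqref{pole} $j\le N-1$ times in $h$ and evaluate at $h=\frac12$ and at this zero. This determines $f^{(j)}(\frac12)$ from the lower derivatives of $f$ and the $h$-derivatives of $(K,w)$ of order at most $j$. The system then determines those of order $j+1$. By induction, all these quantities are the same for the two solutions.
\end{proof}

Let $h_0=O(\nu)$ be the solution of $K(0,h_0)=0$, and let $\cT(h)=\int dx/\sqrt{2K}$, integrated between the two zeros of $K(\cdot,h)$. Since $K$ has a simple zero as a function of $x^2$, the function $\cT$ is holomorphic near $[h_0,\frac12]$. We have
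\[
K=h+c_1-\tfrac12x^2-\nu\Pi+O(\nu^2).
\]
The first-order formula for the period of a perturbed oscillator and \eqref{tau} give
\begin{equation}\label{period}
\cT(h)=\pi\bigl(1+\nu\tau_\ba(h)\bigr)+O(\nu^2),
\end{equation}
uniformly on a complex neighborhood, where $\tau_\ba$ is continued as a polynomial. Define
\[
\mathcal E=\bigl(f(h_0),\ \nu^{-1}\cT'(h_0),\dots,\ \nu^{-1}\cT^{(N-1)}(h_0)\bigr)\in\R^N .
\]
As $\eps\to0$, $\mathcal E$ converges to
\[
\mathcal E_\infty(\ba)=\bigl(1+g_\ba(0),\ \pi\tau_\ba'(0),\dots,\ \pi\tau_\ba^{(N-1)}(0)\bigr).
\]
This is a linear, triangular and invertible function of $\ba$.

Suppose that $\ba$ and $\eps$ are small and that $\mathcal E=0$. Then $f\asymp h-h_0$ on $[h_0,\frac12]$. Define $h(x,u)$ by $K(x,h)=u^2/2$, and on the disc $\{h\le\frac12\}$ put
\[
Y(x,u)=\int_0^u\frac{f}{K_h}\,du' .
\]
This function is analytic, even in $x$ and odd in $u$, and $Y_u\asymp x^2+u^2$. In the coordinates $(x,h)$ we have $Y_h=f/u$.

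By the second equation of \eqref{system}, $Y_x-w/u$ is independent of $h$. The same equation shows that it tends to zero as $u\to0$. Hence $Y_x=w/u$. The curve $\Gamma$ satisfies the same relation, so it is the image of $\{h=\frac12\}$ under $(x,u)\mapsto(x,Y)$. Inside $\Gamma$, the function $\psi$ defined by $d\psi=f\,dh$ now has velocity $(u,w)$ and vorticity $1/f$. It is therefore a stationary Euler flow away from the origin, and $\cT$ is its half-period.

This flow joins $\psi^{\rm in}$ along $\Gamma$ in a $C^1$ manner. By Lemma~\ref{fill}, the vorticity is a $C^{N-1,1}$ function of $\psi$ across $\Gamma$. By elliptic regularity, the joined function is of class $C^N$ away from the origin. Its pressure is $C^1$, since $\nabla p=-\ddot z$ is analytic in $(x,u)$.

\subsection{Gluing to the wall flow}

We return to the original variables and choose $\Theta_e$ and $\ba$.

\begin{lemma}\label{glue}
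There is a sequence $\eps\to0$, with $\Theta_e\to\Theta_0$ and $\ba\to0$, along which $\mathcal E=0$ and $\psi^{\rm in}$ continues to a solution of
\begin{equation}\label{out}
\Delta\psi=F_0(\psi)+\frac4\eps e^{-2\psi/\eps}\quad\text{for }b/2<y<d,\qquad\psi_y=0\quad\text{on }y=d .
\end{equation}
These solutions converge smoothly to $\psi_0$ on $y\ge3b/4$.
\end{lemma}

\begin{proof}
Let $\beta$ be an even periodic function which is close in $C^{2,1/2}$ to $\beta_0=\psi_0(\cdot,b/2)$. By the choice of $b$, there is a unique solution $\psi_\beta$ near $\psi_0$ of \eqref{out}, with the exponential term omitted, which equals $\beta$ on $y=b/2$. For a large integer $n$ set
\[
\eps=\frac1{(2n+1)\pi}\int_0^L\partial_y\psi_\beta(x,b)\,dx .
\]
The exponential term is $O(e^{-c/\eps})$. So \eqref{out} has a solution $\psi^{\rm out}=\psi_\beta+O(e^{-c/\eps})$ with the same boundary data.

On $b/2\le y\le b'$ this function solves Liouville's equation. We claim that on $b/2\le y\le b$ it has the form \eqref{liou}, with a function $\Theta^{\rm out}$ whose imaginary part is even, periodic and equal to $\psi_\beta+O(\eps)$ in $C^1$.

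Represent $\psi^{\rm out}$ on the universal cover by a function $G$ which vanishes at a point $z_0$. Since $|G'|/(1+|G|^2)=\eps^{-1}e^{-\psi^{\rm out}/\eps}$, the function $G$ is exponentially small over two periods. Define $\Phi$ by $G'=(i/\eps)e^{i\Phi/\eps}$. Then
\[
\Im\Phi=\psi^{\rm out}-\eps\log(1+|G|^2)=\psi_\beta+O(e^{-c/\eps}).
\]
The translation by $L$ acts on $G$ by a rotation of the sphere. This rotation moves $0$ by an exponentially small amount. Its derivative at $0$ is $G'(z_0+L)/G'(z_0)$, which is exponentially close to $-1$ by the choice of $\eps$. Hence it has a fixed point exponentially close to $0$. Moving this point to $0$, we may assume that $G(z+L)=\mathsf mG(z)$ with $\mathsf m=-1+o(1)$. This determines $|G|$ uniquely, so $|G|$ is even in $x$ and depends continuously on $\beta$.

Now integrate $G'$ from $z$ up to $y=b'$, along one period, and down to $z+L$. The horizontal part is negligible by the choice of $b$. On the vertical parts $\Im\Phi$ is increasing, and an integration by parts gives
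\[
G=e^{i\Phi/\eps}\bigl(1/\Phi'+O(\eps)\bigr)\qquad\text{for }b/2\le y\le b .
\]
Thus $\Theta^{\rm out}=-i\eps\log G$ has the claimed properties.

Let $\Theta_e$ be the potential whose imaginary part vanishes on $y=0$ and equals $\Im\Theta^{\rm out}$ on $y=b$. Construct $\psi^{\rm in}$ and $\mathcal E$ from $(\Theta_e,\ba,\eps)$, and put $\mathcal B_n(\beta,\ba)=\psi^{\rm in}(\cdot,b/2)$. The maps $\mathcal B_n$ are continuous and compact. They converge uniformly to the map $\mathcal B_\infty(\beta)$ which restricts to $y=b/2$ the harmonic function equal to $0$ on $y=0$ and to $\psi_\beta$ on $y=b$.

The point $\beta_0$ is a nondegenerate fixed point of $\mathcal B_\infty$. Indeed, a fixed vector of the differential produces two solutions of the linearized equation which agree on $y=b/2$ and $y=b$, and hence in between. Together they form an element of the kernel in Proposition~\ref{outer}(a), which must vanish.

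The Leray-Schauder degree of $(\beta-\mathcal B_\infty,\mathcal E_\infty)$ on small balls about $(\beta_0,0)$ is therefore nonzero. For large $n$ we obtain solutions of $\beta=\mathcal B_n(\beta,\ba)$, $\mathcal E=0$, which converge to $(\beta_0,0)$.

For such a solution consider the harmonic function $\zeta=\Im(\Theta-\Theta^{\rm out})$ on $b/2\le y\le b$. It vanishes on $y=b$. On $y=b/2$ the two expressions \eqref{liou} agree. At a positive maximum of $\zeta$ on this line we would have $\zeta_x=0$ and $\zeta_y\le0$. Since both derivatives have positive real part, this gives $|\Theta'|\le|(\Theta^{\rm out})'|$. Then \eqref{liou} gives $\psi^{\rm in}>\psi^{\rm out}$, a contradiction. A negative minimum is excluded in the same way. Hence $\zeta=0$, and $\psi^{\rm in}=\psi^{\rm out}$ on the overlap.
\end{proof}

We fill the core as in the previous subsection and extend the result evenly across $y=0$ and $y=d$. Since $L/2d\in\Z$, this gives a stationary Euler flow on the square torus $\R^2/L\Z^2$, whose singular set $\Sigma$ is the image of $L\Z\times2d\Z$. With $T=\cT(h_0)$ it satisfies Proposition~\ref{flow}(i) and the first assertion of (ii).

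\section{Minimality of the trajectories}\label{minimality}

In this section we complete the proof of Proposition~\ref{flow}. We take $\eps$ small in Lemma~\ref{glue}, use the normalization of Section~\ref{layer}, and set
\[
\lambda=r^2 .
\]
By \eqref{period}, $T=\pi+O(r^2)$. We write $|z|_\Sigma$ for the distance from $z$ to $\Sigma$. The first estimate is Brenier's condition up to an error of order $r^2$.

\begin{lemma}\label{hess}
Away from $\Sigma$ we have
\begin{equation}\label{hessbound}
\nabla^2(p-\lambda\psi)\le\bigl(1+Cr^2-c|z|_\Sigma^2\bigr)\Id,\qquad|\nabla p|\le C(|z|_\Sigma+r).
\end{equation}
Moreover, for each fixed $R$ we have $p_y\le Cr^3$ on $\{y\ge0,\ |z|\le Rr\}$.
\end{lemma}

\begin{proof}
We may assume that $|x|\le L/2$ and $0\le y\le d$. For $y\ge3b/4$ the claim follows from Proposition~\ref{outer}(b) and Lemma~\ref{glue}.

For $y\le3b/4$, consider first $p_e=-\frac12|\Theta_e'|^2$. This function is even in both variables, with $\nabla^2p_e(0)=\mathrm{diag}(1,-1)$. Near the origin the top eigenvalue of its Hessian is therefore smooth and even. For $\Theta_0$ this eigenvalue has a nondegenerate maximum at the origin, by Proposition~\ref{outer}(b). Since $\Theta_e\to\Theta_0$, we obtain $\nabla^2p_e\le(1-c|z|^2)\Id$. Also $\partial_yp_e\le0$ near the origin for $y\ge0$.

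Outside the core we use \eqref{lioup} and the bounds $\partial^j(\Theta-\Theta_e)=O(r^{5-j})$ for $1\le j\le5$. Apart from $-\eps\mathsf tJ$, the terms of $p$ contribute $\nabla p_e+O(r^3)$ to the gradient and $\nabla^2p_e+O(r^2)$ to the Hessian. We have $J=O(y+r^3)$ and $J_x=O(y+r^2)$, and the other derivatives of $J$ of order at most two are bounded.

Put $\varrho=y/\eps$, $\varsigma=\Im\Theta/\eps$ and $\mathsf s=1-\mathsf t^2=O(e^{-c\varrho})$. Then
\[
\varsigma_x=O(1+\varrho),\qquad\varsigma_{xx}=-\varsigma_{yy}=O(r^{-1}+\varrho),\qquad\varsigma_y,\ \varsigma_{xy}=O(1/\eps).
\]
It follows that $\nabla(\eps\mathsf tJ)=O(r^3)$ and that, with $E_{22}=\mathrm{diag}(0,1)$,
\[
\nabla^2(\eps\mathsf tJ)=O(r^2)+O\bigl(\mathsf s(\varrho+r^{-1})\bigr)E_{22},\qquad
\nabla^2\psi=O(1)+\eps^{-1}\mathsf s\,|\Theta'|^2E_{22}.
\]
Since $\lambda/\eps\asymp r^{-2}$, the $E_{22}$ term of $\lambda\nabla^2\psi$ dominates that of $\nabla^2(\eps\mathsf tJ)$ when $\varrho\le r^{-1}$. For larger $\varrho$ the latter is $O(r^2)$. This proves the lemma outside the core.

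In the core, $p_x=-rK_{\hat x}$ and $p_y=-\eps r\,\hat u\,\hat w_{\hat x}$, with derivatives taken at fixed $h$. The functions $K_{\hat x}=-\hat x+O(\nu)$ and $\hat u\,\hat w_{\hat x}$ are uniformly analytic in $(\hat x,\hat u)$. The quotient $Y_{\hat x}/Y_{\hat u}$ is bounded, because $Y_{\hat x}$ is odd in both variables. The chain rule now gives
\begin{equation}\label{corehess}
\begin{aligned}
p_{xx}&=1+O(r^2),&p_{xy}&=O(\eps),&p_{yy}&=O(1/Y_{\hat u}),\\
\psi_{xx}&=O(\eps),&\psi_{xy}&=O(1),&\psi_{yy}&=1/(\eps Y_{\hat u}).
\end{aligned}
\end{equation}
Again $\lambda\psi_{yy}$ dominates $p_{yy}$, and $|z|=O(r)$. The lemma follows.
\end{proof}

The error in \eqref{hessbound} matters only near $\Sigma$, where we need a finer argument. For fixed large $R$, let $Z$ be the invariant disc $\{\hat h\le R\}$ around the origin. By \eqref{expand} and \eqref{corehess}, for small $\eps$ we have $\psi_{yy}\ge c/\eps$ and $\psi_{xx}=O(\eps)$ on $Z$. Hence $(x,u)$ are coordinates on $Z$, and
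\begin{equation}\label{kappa}
dm:=(\omega-\lambda)\,dx\,dy=\varkappa\,dx\,du,\qquad\varkappa=1-\frac{\lambda-\psi_{xx}}{\psi_{yy}}\in(0,1)\quad\text{on }Z\setminus\{0\}.
\end{equation}
The measure $m$ is invariant under the flow. We extend $\varkappa$ by zero outside $Z$.

\begin{lemma}\label{twist}
On $Z$ we have $\partial_uX_t>0$ for $0<t<T$. Consequently, two distinct trajectories in $Z$ have the same $x$-coordinate at no more than one time in $(0,T)$.
\end{lemma}

\begin{proof}
We work in core variables. By \eqref{expand} and Lemma~\ref{fill}, the flow is given by
\[
\dot x=u,\qquad\dot u=-x-\nu\Pi'(x)+O(\nu^2),
\]
with the error measured in $C^2$. Hence \eqref{period} holds in $C^1$ outside the core as well, with $\tau_\ba$ given by \eqref{tau}.

Let $\delta(h)=\cT(h)-T$, so that $\delta'=O(\nu)$. We claim that $\delta'\ge0$. Away from $h_0$ this holds because $\tau_0'>0$ and $\ba\to0$. Near $h_0$ it holds because the first $N-1$ derivatives of $\cT$ vanish at $h_0$, while $\nu^{-1}\cT^{(N)}$ is close to $\pi\tau_0^{(N)}(0)>0$.

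By symmetry $\gamma_{\cT(h)}=-\Id$ on each orbit, so $X_T=-X_{-\delta(h)}$. Since $h_u=u(1+o(1))$, differentiation gives
\[
\partial_uX_T=\delta\,(1+o(1))+\delta'h_u\bigl(u+O(\delta)\bigr)\ge0 .
\]
The function $t\mapsto\partial_uX_t$ is $C^1$-close to $\sin t$ on $[0,3\pi/2]$. It therefore has exactly one positive zero in this interval, and we have just shown that this zero is at least $T$. The second assertion follows because the flow is autonomous and the vertical sections of $Z$ are intervals.
\end{proof}

\begin{lemma}\label{crossing}
Let $z(t)=\gamma_t(a)$ with $a\ne0$, and let $\tilde z=(\tilde x,\tilde y)$ be a $C^1$ curve in the interior of $Z$ with the same endpoints. Then $\cS(\tilde z)\ge\cS(z)$, with equality only if $\tilde z=z$.
\end{lemma}

\begin{proof}
Put $\tilde u=u(\tilde z)$, $\tilde w=w(\tilde z)$ and $V=\dot{\tilde x}-\tilde u$. We will prove that
\begin{equation}\label{crofton}
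\cS(\tilde z)-\cS(z)\ge\int_0^T\Bigl(\tfrac12(\dot{\tilde y}-\tilde w)^2+\int_{E(E+V)<0}|E+V|\,\bigl(1-\varkappa(\tilde x,\tilde u-E)\bigr)\,dE\Bigr)dt .
\end{equation}
By \eqref{kappa} the right side is nonnegative, and it vanishes only if $\dot{\tilde z}=\bu(\tilde z)$. In that case $\tilde z=z$, since the orbit of $a$ avoids the origin. Both sides of \eqref{crofton} are continuous under $C^1$ convergence of $\tilde z$. So we may assume that $\tilde z$ also avoids the origin.

The integrand of $\cS$ is $\frac12|\dot z-\bu|^2\,dt+\alpha$, where
\[
\alpha=u\,dx+w\,dy-\lambda y\,dx-(h-\lambda\psi)\,dt,\qquad d\alpha=(\omega-\lambda)(dy\wedge dx-d\psi\wedge dt).
\]
The trajectories are the characteristics of $d\alpha$. Let $n(a')$ be the counterclockwise winding number about $a'$ of the loop $t\mapsto\gamma_t^{-1}(\tilde z(t))$. Stokes' theorem gives
\begin{equation}\label{stokes}
\cS(\tilde z)-\cS(z)=\frac12\int_0^T\bigl(V^2+(\dot{\tilde y}-\tilde w)^2\bigr)dt-\int_Zn\,dm .
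\end{equation}

For $a'\in Z$ let $(D(t),E(t))$ be the difference $\tilde z(t)-\gamma_t(a')$, computed in the coordinates $(x,u)$. Then $\dot D=E+V$. For almost every $a'$ this path avoids the origin, begins and ends off the axis $D=0$, and crosses that axis transversally. A crossing is counterclockwise exactly when $E(E+V)<0$. Let $N_-$ and $N_+$ be the numbers of counterclockwise and clockwise crossings.

If $\tilde z$ is replaced by $z$, then all crossings are clockwise, and by Lemma~\ref{twist} their number $N_0$ is at most one. The two paths have the same endpoints and differ, up to homotopy, by $n(a')$ turns about the origin. Hence $N_+-N_-=N_0-2n$. In particular $N_-\ge2n-1$, and so $N_-\ge n$.

We parametrize the crossings by $(t,E)$, through $a'=\gamma_t^{-1}(\tilde x,\tilde u-E)$. The area formula and the invariance of $m$ give
\[
\int_Zn\,dm\le\int_ZN_-\,dm=\int_0^T\int_{E(E+V)<0}|E+V|\,\varkappa(\tilde x,\tilde u-E)\,dE\,dt .
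\]
Since $\int_{E(E+V)<0}|E+V|\,dE=V^2/2$, substituting in \eqref{stokes} proves \eqref{crofton}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flow}]
In view of Section~\ref{layer} and Lemma~\ref{twist}, only (iii) remains. Let $z(t)=\gamma_t(a)$ with $a\notin\Sigma$. Since $\lambda T<\frac12$ for small $\eps$, the functional $\cS$ has a minimizer $\tilde z=z+\zeta$ with the same endpoints. Suppose that $\zeta\ne0$. We will show that both curves lie in a disc $Z$, with $R$ independent of $\eps$ and $a$. This contradicts Lemma~\ref{crossing}.

We apply Taylor's formula to the $C^1$ function $p-\lambda\psi$, using \eqref{hessbound} and the elementary bound
\[
\int_0^1(1-\vartheta)\,|z+\vartheta\zeta|_\Sigma^2\,d\vartheta\ge c\bigl(|z|_\Sigma^2+\min(|\zeta|,1)^2\bigr).
\]
Since $z$ is a critical point of $\cS$ and $T=\pi+O(r^2)$, we obtain
\[
0\ge\cS(\tilde z)-\cS(z)\ge\frac12\int_0^T\Bigl(|\dot\zeta|^2-\frac{\pi^2}{T^2}|\zeta|^2\Bigr)dt-Cr^2\|\dot\zeta\|_{L^2}^2+c\int_0^T\bigl(|z|_\Sigma^2+\min(|\zeta|,1)^2\bigr)|\zeta|^2\,dt .
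\]
Write $\zeta=\zeta_0\sin(\pi t/T)+\zeta^\perp$, with $\zeta_0\in\R^2$ and $\zeta^\perp$ orthogonal to the first sine mode. The first integral term is at least $\frac38\|\dot\zeta^\perp\|_{L^2}^2$. Hence $\|\dot\zeta^\perp\|_{L^2}\le Cr|\zeta_0|$. In particular $\zeta_0\ne0$, and $|\zeta|\ge|\zeta_0|/2$ on the middle third of $[0,T]$. The inequality then gives
\[
\|\zeta\|_{H^1}\le Cr,\qquad\int_{T/3}^{2T/3}|z|_\Sigma^2\,dt\le Cr^2 .
\]

By \eqref{hessbound}, $\int|\ddot z|\,dt\le Cr$ on the middle third. There $z$ is thus within $O(r)$ of a uniform motion in $C^1$, and the second bound forces its speed to be $O(r)$. So at some time $z$ lies within $Cr$ of a point of $\Sigma$, which we take as the origin, and $|u(z)|\le Cr$. Outside the core, \eqref{lioup} gives
\begin{equation}\label{ulower}
u\ge c\min(y/\eps,1)-Cr\qquad\text{for }y\ge0\text{ near the origin}.
\end{equation}
Hence $|y|\le C\eps r$ at that time. It follows that $z$ lies on an orbit with $\hat h\le C$, and that $|\tilde z|\le Cr$ at all times.

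The minimizer satisfies the Euler-Lagrange equations
\[
\ddot{\tilde x}=-p_x+\lambda(\psi_x+\dot{\tilde y}),\qquad\ddot{\tilde y}=-p_y+\lambda(u-\dot{\tilde x}).
\]
The first gives $|\dot{\tilde x}|\le Cr$. At a positive interior maximum of $\tilde y$, the second equation and Lemma~\ref{hess} give
\[
u\le\dot{\tilde x}+p_y/\lambda\le Cr .
\]
By \eqref{ulower}, $\tilde y\le C\eps r$ at such a point, and the same bound holds at the endpoints. The symmetric argument bounds $\tilde y$ from below. Thus $\tilde z$ is bounded in core variables, independently of $\eps$ and $a$. It lies in the interior of $Z$ for a fixed $R$, which completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arnold} V.~I. Arnold, \emph{Sur la g\'eom\'etrie diff\'erentielle des groupes de Lie de dimension infinie et ses applications \`a l'hydrodynamique des fluides parfaits}, Ann. Inst. Fourier \textbf{16} (1966), 319--361.

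\bibitem{Aubry} S. Aubry and P.~Y. Le Daeron, \emph{The discrete Frenkel-Kontorova model and its extensions I}, Physica D \textbf{8} (1983), 381--422.

\bibitem{BGK} I.~B. Bernstein, J.~M. Greene and M.~D. Kruskal, \emph{Exact nonlinear plasma oscillations}, Phys. Rev. \textbf{108} (1957), 546--550.

\bibitem{Brenier} Y. Brenier, \emph{The least action principle and the related concept of generalized flows for incompressible perfect fluids}, J. Amer. Math. Soc. \textbf{2} (1989), 225--255.

\bibitem{BrenierHydro} Y. Brenier, \emph{Homogeneous hydrostatic flows with convex velocity profiles}, Nonlinearity \textbf{12} (1999), 495--512.

\bibitem{DHM} T.~D. Drivas, P. Heslin and G. Misio{\l}ek, \emph{Distance geometry and a hydrodynamical Hopf-Rinow criterion}, arXiv:2610.03926.

\bibitem{DMSY} T.~D. Drivas, G. Misio{\l}ek, B. Shi and T. Yoneda, \emph{Conjugate and cut points in ideal fluid motion}, arXiv:2105.11869.

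\bibitem{EE} C.~J. Earle and J. Eells, \emph{A fibre bundle description of Teichm\"uller theory}, J. Differential Geom. \textbf{3} (1969), 19--43.

\bibitem{EM} D.~G. Ebin and J. Marsden, \emph{Groups of diffeomorphisms and the motion of an incompressible fluid}, Ann. of Math. \textbf{92} (1970), 102--163.

\bibitem{EMP} D.~G. Ebin, G. Misio{\l}ek and S.~C. Preston, \emph{Singularities of the exponential map on the volume-preserving diffeomorphism group}, Geom. Funct. Anal. \textbf{16} (2006), 850--868.

\bibitem{GG} J.-M. Gambaudo and \'E. Ghys, \emph{Enlacements asymptotiques}, Topology \textbf{36} (1997), 1355--1379.

\bibitem{Heslin} P. Heslin, \emph{Two-point boundary value problems on diffeomorphism groups}, arXiv:2110.12278.

\bibitem{KMS} B. Khesin, G. Misio{\l}ek and A. Shnirelman, \emph{Geometric hydrodynamics in open problems}, arXiv:2205.01143.

\bibitem{Liouville} J. Liouville, \emph{Sur l'\'equation aux diff\'erences partielles $\frac{d^2\log\lambda}{du\,dv}\pm\frac{\lambda}{2a^2}=0$}, J. Math. Pures Appl. \textbf{18} (1853), 71--72.

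\bibitem{Nishida} T. Nishida, \emph{A note on a theorem of Nirenberg}, J. Differential Geom. \textbf{12} (1977), 629--633.

\bibitem{Parker} E.~N. Parker, \emph{Topological dissipation and the small-scale fields in turbulent gases}, Astrophys. J. \textbf{174} (1972), 499--510.

\bibitem{SZ} S. Schiffer and M. Zizza, \emph{On Shnirelman's inequality in 2D: irreversible behavior and Euler-Lagrange variational formulation}, arXiv:2609.31294.

\bibitem{Shn85} A.~I. Shnirelman, \emph{On the geometry of the group of diffeomorphisms and the dynamics of an ideal incompressible fluid}, Math. USSR-Sb. \textbf{56} (1987), 79--105.

\bibitem{Shn04} A.~I. Shnirelman, \emph{Regularity of variational weak solutions of the Euler equations}, abstract 1001-35-424, AMS Meeting, Evanston, 2004.

\bibitem{Stuart} J.~T. Stuart, \emph{On finite amplitude oscillations in laminar mixing layers}, J. Fluid Mech. \textbf{29} (1967), 417--440.

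\bibitem{ZHQB} Y. Zhou, Y.-M. Huang, H. Qin and A. Bhattacharjee, \emph{Constructing current singularity in a 3D line-tied plasma}, arXiv:1705.03390.

\end{thebibliography}

\end{document}
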